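\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ts}{\mathsf T}
\newcommand{\jk}{\langle k\rangle}
\newcommand{\ep}{\epsilon}
\newcommand{\vs}{\varsigma}

\begin{document}

\title[The gravity water wave kinetic equation]{Well-Posedness above the Scaling Threshold and Finite-Time Blow-up for the Gravity Water Wave Kinetic Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

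\begin{abstract}
We study the four-wave kinetic equation for deep-water gravity waves in dimension $d\ge2$. First, we prove local existence, uniqueness and stability for all nonnegative data bounded by a multiple of $\jk^{-s}$ with $s>d+\frac{11}4$. This is the exponent dictated by scaling, and no derivatives are required. Second, we prove that the local theory cannot be made global. Every nonzero isotropic datum in this class with an arbitrarily small amount of regularity (H\"older continuity suffices) blows up in finite time. As a consequence, for $s<d+\frac{11}4$ there are smooth data, arbitrarily small in $L^\infty_s$, that blow up arbitrarily fast.
\end{abstract}

\maketitle

\section{Introduction}

Hasselmann's kinetic equation \cite{H} describes the action spectrum of weakly nonlinear gravity waves on deep water. Its Kolmogorov--Zakharov spectrum $|k|^{-4}$ carries energy to small scales but holds only a finite amount of energy at large $|k|$. Wave turbulence theory therefore predicts that a rapidly decaying spectrum develops a heavy tail in finite time \cite{ZLF}.

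The mathematical theory is recent. Pan and Wu \cite{PW} constructed local solutions for data with high polynomial decay. Deng, Ionescu and Pusateri \cite{DIP} then proved local well-posedness in a weighted Sobolev space. These results leave open how much decay is needed and whether the solutions are global. This paper addresses both questions.

\subsection{Setup and main results}
Let $d\geq2$, $\omega_j=|k_j|^{1/2}$ and $f_j=f(t,k_j)$, where the index $0$ is usually omitted. The equation is
\begin{equation}\label{WKE}\tag{WKE}
\partial_tf=\Qc[f]:=\iiint \Ts^2\,\delta(\Sigma)\delta(\Omega)\big[f_2f_3(f_1+f)-ff_1(f_2+f_3)\big]\,dk_1dk_2dk_3 .
\end{equation}
Here $\Sigma=k+k_1-k_2-k_3$ and $\Omega=\omega+\omega_1-\omega_2-\omega_3$. The interaction coefficient $\Ts$ is that of \cite{PW}, recalled in \eqref{eq:T}. It is homogeneous of degree $3$, so \eqref{WKE} is invariant under
\begin{equation}\label{eq:scaling}
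f\mapsto a\lambda^{-s_c}f(a^2t,k/\lambda),\qquad s_c:=d+\tfrac{11}{4}.
\end{equation}
We write $\|f\|_{p,s}=\|\jk^sf\|_{L^p}$ for the norm of $L^p_s$. The scale-invariant $L^2$ norm is $\|f\|_*=\||k|^{s_c-d/2}f\|_{L^2}$.

\begin{df}
A \emph{solution} on $[0,T]$ is a function $f\ge0$ such that $\sup_{t\le T}\|f(t)\|_{\infty,\sigma}<\infty$ for some $\sigma>s_c$ and $f(t)=f_0+\int_0^t\Qc[f]$ almost everywhere. A solution on $[0,T^*)$ is a solution on every compact subinterval.
\end{df}

\begin{thm}\label{thm:LWP}
Let $s>s_c$ and $0\le f_0\in L^\infty_s$. Then \eqref{WKE} has a unique maximal solution, defined on $[0,T^*)$ with $T^*\ge c_{d,s}\|f_0\|_{\infty,s}^{-2}$. It has the following properties.
\begin{enumerate}
\item $f\in C([0,T^*);L^\infty_\sigma)\cap C^1([0,T^*);L^1)$ for all $\sigma<s$. The action, momentum and energy $\int(1,k,\omega)f\,dk$ are conserved.
\item Let $\sigma\ge0$. If $f_0\in L^p_\sigma$ with $1<p<\infty$, then $f\in L^\infty_{\rm loc}([0,T^*);L^p_\sigma)$. If $f_0\in L^\infty_\sigma\cap L^3_{\sigma+2}$, then $f\in L^\infty_{\rm loc}([0,T^*);L^\infty_\sigma)$.
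\item Let $\Hc(f,g)=\int\frac{(f-g)^2}{f+g}\,dk$. Two solutions bounded by $M$ in $L^\infty_\sigma$, $\sigma>s_c$, satisfy
\[\Hc(f(t),g(t))\le Ce^{CM^2t}\,\Hc(f_0,g_0).\]
\item If $T^*<\infty$, then $\int_0^{T^*}\|f\|_{\infty,\sigma}^2dt=\infty$ for all $\sigma>s_c$. If moreover $f_0$ is radial, then $\|f(t)\|_*\ge c\,(T^*-t)^{-1/2}$.
\end{enumerate}
\end{thm}

Note that $\|f-g\|_1^2/\|f+g\|_1\le\Hc(f,g)\le\|f-g\|_1$, so (3) gives continuous dependence in $L^1$.

\begin{thm}\label{thm:BU}
Let $s>s_c$, and let $f_0(k)=F_0(|k|^{1/2})\in L^\infty_s$ be nonnegative and not identically zero. Assume one of the following.
\begin{enumerate}
\item[(a)] For some $C,\ep>0$, $\int_0^\infty|F_0(x+h)-F_0(x)|\,x^{2d-1}dx\le Ch^\ep$ for $0<h\le1$.
\item[(b)] For some $N$, $f_0(k)\ge|k|^{-N}$ for all large $|k|$.
\end{enumerate}
Then $T^*<\infty$. In particular $\|f(t)\|_*\to\infty$ as $t\uparrow T^*$.
\end{thm}

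Condition (a) holds for every H\"older continuous radial datum in $L^\infty_s$, and for indicator functions of annuli. There is no condition on the size of the datum.

\begin{cor}\label{cor:sharp}
For every $s<s_c$ and $\ep>0$ there is a radial $0\le f_0\in C_c^\infty(\R^d)$ with $\|f_0\|_{\infty,s}\le\ep$ and $T^*\le\ep$.
\end{cor}

\begin{remark}
We expect that every nonzero solution blows up. We do not prove this for non-radial data, or for radial data satisfying neither (a) nor (b). We also do not treat the endpoint $s=s_c$, or the continuation of solutions past $T^*$ in a class with heavier tails.
\end{remark}

\subsection{Comparison with earlier work and our approach}
The theorem of \cite{PW} assumes $f_0\in L^2_{22+5d}\cap L^\infty_{12+4d}$. This space is contained in $L^3_{14+4d}$, so Theorem~\ref{thm:LWP} contains that result, including the propagation of both norms. For $d=2$ the required pointwise decay drops from $|k|^{-20}$ to $|k|^{-19/4-}$, and the $L^2$ hypothesis disappears. The theorem of \cite{DIP} concerns $d=2$ and uses four derivatives and an $L^2$ weight of order at least $30$. It propagates these derivatives and allows a mild singularity at $k=0$, which we do not address. Smooth radial data supported in an annulus are admissible in both papers, and Theorem~\ref{thm:BU} applies to them.

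Sharp decay thresholds are known for other four-wave equations \cite{GIT,Zhu}. There the collision operator is bounded on $L^\infty_s$, a property that fails for rapidly growing kernels \cite{AL}. Finite-time condensation or energy transfer has been proved for isotropic equations with other dispersion laws and kernels \cite{EV,SoT,StT}. We know of no earlier blow-up result for \eqref{WKE}.

We borrow several ideas. The splitting of $\Qc$ into a dissipative and a bounded part is due to \cite{PW}, as is the bound $\Ts^2\lesssim|k|^2|k_1|^4$. The leading term in Proposition~\ref{prop:T} was found by Geogjaev and Zakharov \cite{GZ}, and we include a proof with a uniform remainder. The description of long--short interactions as a diffusion comes from the physics literature \cite{Z,KNPS}. Our weighted $L^p$ bound follows Davies \cite{D}, and the passage to $L^\infty$ is a truncation in the manner of De Giorgi. The use of averages of $\log f$ for lower bounds goes back to Nash \cite{N}.

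\subsection{Outline of the proof}
Every resonant quartet consists of two comparable long waves and two comparable short waves. Each pair makes the other perform symmetric jumps. This gives weighted $L^p$ bounds whose growth rate is scale invariant. A weighted $L^2$ estimate for the difference of two solutions loses powers of $|k|$. We therefore combine it with an estimate for $\Hc$, and the dissipation in the first absorbs the one bad term in the second.

For blow-up, put $y=\log\omega$ and $n=2d$. At high frequency a radial solution approximately obeys
\[\partial_tF=A\,(F_{yy}+nF_y),\]
where $A=A(t,y)$ is a truncated version of $\|f(t)\|_*^2$ that increases with $y$. This diffusion carries action toward $y=\infty$ at speed $nA$. It would violate energy conservation unless other interactions stopped it. We show that those interactions are controlled by increments of $A$ in $y$, so most paths moving at speed $nA$ hardly feel them. The outcome is a dichotomy: if $\int A(t,Y)\,dt\ge KY$ for one large $Y$, then the same holds with $Y$ replaced by a fixed multiple of $Y$. Hence $\int A(t,Y)\,dt<KY$ on the whole lifespan. The conservation laws give $A\ge a_0>0$, so the lifespan is finite.

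Section~\ref{sec:kernel} studies the kernel, Section~\ref{sec:apriori} proves the a priori bounds, and Section~\ref{sec:transport} proves the transport estimate. The theorems are proved in Section~\ref{sec:proofs}. Some auxiliary lemmas are deferred to the Appendix.

\section{The Collision Kernel}\label{sec:kernel}

For a splitting $(i,j;l,m)$ of the four waves into two pairs, and a sign $\pm$, set $\mathsf s=\omega_i\pm\omega_j$, $X=1\mp\hat k_i\cdot\hat k_j$, $Y=1\mp\hat k_l\cdot\hat k_m$ and
\[
\Cc_\pm(i,j;l,m)=\pm2\mathsf s^2\Big(\frac X{\omega_l\omega_m}+\frac Y{\omega_i\omega_j}\Big)+(2-X)(2-Y)+\frac{4\mathsf s^2XY}{|k_i\pm k_j|-\mathsf s^2}.
\]
With $\Pi=\omega\omega_1\omega_2\omega_3$, the coefficient of \cite[Section 2]{PW} reads
\begin{equation}\label{eq:T}
\Ts=-\frac{\Pi^{3/2}}{16\pi^2}\Big(-12+\Cc_+(1,0;2,3)+\Cc_-(1,3;0,2)+\Cc_-(1,2;0,3)\Big).
\end{equation}
On the resonant set $\Sigma=\Omega=0$, the two pairs of a splitting give the same $\mathsf s^2$ and the same $|k_i\pm k_j|$. So \eqref{eq:T} already has the scattering symmetries, and the symmetrization in \cite{PW} does not change it.

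\subsection{Long--short asymptotics}
Call a resonant quartet \emph{ordered} if $|k_1|<|k|$ and $|k_2|<|k_3|$. Put
\[q=k_1-k_2=k_3-k,\qquad \eta=\omega_1-\omega_2=\omega_3-\omega.\]
Ordered quartets satisfy
\begin{equation}\label{eq:kin}
\tfrac12\omega\le\omega_3\le2\omega,\qquad \tfrac14\omega_1\le\omega_2\le4\omega_1,\qquad|\eta|\le\frac{|q|}{\omega+\omega_3}\le\frac{\omega_1^2+\omega_2^2}{\omega+\omega_3}.
\end{equation}
The first and third statements are immediate. For the second, note that
\[\tfrac12\omega_1\le\omega+\omega_1-|k+k_1|^{1/2}=\omega_2+\omega_3-|k_2+k_3|^{1/2}\le2\omega_2,\]
and exchange the incoming and outgoing pairs.

\begin{prop}\label{prop:T}
Let $\alpha=\hat k_1\cdot\hat k$, $\beta=\hat k_2\cdot\hat k$ and $\kappa=\hat k_1\cdot\hat k_2$. Uniformly over ordered quartets,
\[\Ts=\frac{|k||k_1|^2}{8\pi^2}\Big((\alpha+\beta)(1+\kappa)+O(\omega_1/\omega)\Big).\]
\end{prop}

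\begin{proof}
Normalize $|k|=1$ and put $\ep=\omega_1$. We have $\mathsf s^2-|k_i+k_j|\ge2\omega_i\omega_j$ in $\Cc_+$, and $|k_i-k_j|-\mathsf s^2\ge2|\mathsf s|\min(\omega_i,\omega_j)$ in $\Cc_-$. So $\Ts$ is bounded when $\ep$ is bounded below, and we may assume that $\ep$ is small. Then $|\eta|\le|q|=O(\ep^2)$ and $1-\hat k\cdot\hat k_3=O(\ep^4)$, which gives $\Cc_-(1,2;0,3)=O(\ep^2)$.

Denote the other two terms by $\Cc_\pm$. In each of them set
\[a=\pm\frac{\omega_i\omega_j}{\mathsf s^2},\qquad a'=\pm\frac{\omega_l\omega_m}{\mathsf s^2},\qquad\lambda_\pm=\frac{2\mathsf s^2}{\mathsf s^2-|k_i\pm k_j|}.\]
Up to $O(\ep^2)$ we have $a=a'=\pm\ep$, $X=1\mp\alpha$ and $Y=1\mp\beta$. Expanding $|k_i\pm k_j|=\mathsf s^2\sqrt{(1-2a)^2-2a^2X}$ gives
\begin{equation}\label{eq:1/a}
1/a=\lambda_\pm+X/2+a(X-X^2/4)+O(\ep^2),
\end{equation}
and the same holds with $(a',Y)$ in place of $(a,X)$. Therefore
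\begin{equation}\label{eq:Cpm}
\Cc_\pm=2\lambda_\pm\big(1-(1-X)(1-Y)\big)+\big[2XY+(2-X)(2-Y)\big]\pm\ep XY\Big(4-\frac{X+Y}2\Big)+O(\ep^2).
\end{equation}
The sum of $1/a+1/a'$ over both signs is $8+\eta^2\big((\omega_1\omega_2)^{-1}+(\omega\omega_3)^{-1}\big)=8+O(\ep^2)$. Averaging the two versions of \eqref{eq:1/a}, we get
\[\lambda_++\lambda_-=3+\tfrac\ep2(\alpha+\beta)+O(\ep^2),\qquad\lambda_\pm=\pm\ep^{-1}+O(1).\]
Next, $\hat k_3=\hat k+\ep^2e+O(\ep^3)$ with $e=\hat k_1-\hat k_2-(\alpha-\beta)\hat k$. Up to $O(\ep^3)$, the product $(1-X)(1-Y)$ equals $\alpha\beta+\ep^2\alpha\,\hat k_2\cdot e$ in $\Cc_+$, and $\alpha\beta+\ep^2\beta\,\hat k_1\cdot e$ in $\Cc_-$. Also $(\beta\hat k_1-\alpha\hat k_2)\cdot e=(1-\kappa)(\alpha+\beta)$. Summed over both signs, the three terms of \eqref{eq:Cpm} are thus, up to $O(\ep^2)$,
\[6(1-\alpha\beta)+\ep(\alpha+\beta)(3-\alpha\beta-2\kappa),\qquad6(1+\alpha\beta),\qquad\ep(\alpha+\beta)(\alpha\beta-5).\]
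So the bracket in \eqref{eq:T} is $-2\ep(\alpha+\beta)(1+\kappa)+O(\ep^2)$. Finally, $\Pi^{3/2}=\ep^3+O(\ep^4)$.
\end{proof}

\subsection{The isotropic kernel}
Let $\mu$ be the measure $\Ts^2\delta(\Sigma)\delta(\Omega)\,dk\,dk_1dk_2dk_3$ restricted to ordered quartets. It is invariant under $(k,k_1)\leftrightarrow(k_3,k_2)$. Write $x_j=\omega_j$ and $n=2d$, so that $dk=c_dx^{n-1}dx$ on radial functions. Define $W(x,x_1,\eta)$ by
\[2\,d\mu=c_d\,W\,dx\,dx_1\,d\eta\quad\text{on functions of the four frequencies},\]
and extend it by zero to $\R^3$. It is homogeneous of degree $3n+8$. Put $z=|\eta|(x+x_3)/(x_1^2+x_2^2)$.

\begin{prop}\label{prop:W}
\begin{enumerate}
\item $W=0$ unless $z\le1$, and $W\le Cx^{n+4}x_1^{2n+4}\log(2/z)$.
\item $z^2W=x^{n+4}x_1^{2n+4}\big(\Theta(z)+O(x_1/x)\big)$ for ordered frequencies. Here $\Theta$ is even, continuous, positive for $0<|z|<1$, and zero elsewhere.
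\item There is $\delta_0>0$ such that $W\ge cx^{3n+8}$ for ordered frequencies with $|x_j/x_l-1|\le3\delta_0$ for all $j,l$.
\item For each $\mathbf e\in\R^3$ there are $C,\ep>0$ with $\|W(\cdot+h\mathbf e)-W\|_{L^1(|\mathbf x|\le1)}\le Ch^\ep$ for $0<h\le1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $r_j=x_j^2$. Take independent uniform points on spheres of radii $r$ and $r'$. Their difference has density $c\,\mathsf S^{d-3}(rr'|q|)^{2-d}$ at $q$, where $\mathsf S$ is the area of the triangle with sides $r,r',|q|$. Apply this to $(k_1,k_2)$ and to $(k_3,k)$, substitute $|q|=(r_1+r_2)u$, and use Heron's formula. With $z_1=|r_1-r_2|/(r_1+r_2)$ and $\lambda=(r_1+r_2)/(r+r_3)$, we obtain
\begin{equation}\label{eq:W}
W=c\,\Pi^3(r_1+r_2)^{2d-5}(r+r_3)^{d-3}\int_z^1\overline{\Ts^2}\;u^{d-3}\,\mathsf R^{(d-3)/2}\,du,
\end{equation}
where
\[\mathsf R=(1-u^2)(1-\lambda^2u^2)(1-z_1^2/u^2)(1-z^2/u^2).\]
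The bar averages over the cosine $\mathsf t$ of the angle between the components of $k_1$ and $k$ orthogonal to $q$. For $d=2$, $\mathsf t=\pm1$ with equal weights. For $d\ge3$, $\mathsf t$ has density $c(1-\mathsf t^2)^{(d-4)/2}$.

(1) Since $\Ts^2\lesssim r^2r_1^4$ and $u,\mathsf R\le1$, it suffices to show that $\int_z^1u^{-1}\mathsf R^{-1/2}du\lesssim\log(2/z)$. Let $\zeta=x-x_2=x_3-x_1$. The ordering gives $\zeta\ge|\eta|$, and $\zeta\sim x$ if $x_1\ll x$. In all cases $\zeta/x\gtrsim z$. Both $1-\lambda$ and $1-z_1/z$ are at least $c\,\zeta/x$, hence at least $cz$. For $z\ge\frac14$ the integral is therefore at most $C\int_z^1((1-u)(u-z))^{-1/2}du=C\pi$. For $z<\frac14$, the range $[2z,\frac12]$ contributes $C\log(1/z)$. Each of the two end ranges contributes at most $C\int_0^1(w(w+z))^{-1/2}dw\lesssim\log(1/z)$.

(2) By (1) we may assume that $\ep=x_1/x$ is small. Then $\lambda$ and $z_1/z$ are $O(\ep)$, and $1+\kappa=2(1-u^2)+O(\ep)$. The component of $\hat k_1+\hat k_2$ along $q$ is $O(\ep)$. The components of $\hat k_1+\hat k_2$ and $\hat k$ orthogonal to $q$ have lengths $2\sqrt{1-u^2}+O(\ep)$ and $\sqrt{1-z^2/u^2}+O(\ep)$. So $\alpha+\beta=2\mathsf t\sqrt{(1-u^2)(1-z^2/u^2)}+O(\ep)$. Proposition~\ref{prop:T} and the integral bound in (1) give the claim, with
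\[\Theta(z)=c\,z^2\int_{|z|}^1u^{d-3}(1-u^2)^{(d+3)/2}(1-z^2/u^2)^{(d-1)/2}\,du\qquad(|z|\le1).\]

(3) Take equal radii, $u=2^{-1/2}$ and $\mathsf t=-1$. Then $k_1=-k$, $k_3=-k_2$ and $k\perp k_2$. The bracket in \eqref{eq:T} equals $-12+16+1+1\neq0$, and it is continuous nearby. Now use \eqref{eq:W}.

(4) We use the theorem of Comte, Lion and Rolin \cite{CLR}: where it is finite, the volume of the fibres of a globally subanalytic family is a polynomial in finitely many globally subanalytic functions of the parameter and their logarithms. By \eqref{eq:W}, $W$ is the integral in $(u,\mathsf t)$ of a semialgebraic function $\mathcal W\geq0$ (a sum over $\mathsf t$ if $d=2$). By (1), $\mathcal W$ is integrable over bounded sets of $\mathbf x$. Let $\varrho(h)$ be the $L^1$ norm of $\mathcal W(\cdot+h\mathbf e)-\mathcal W$ over $|\mathbf x|\le1$. It is the volume of a semialgebraic family. For small $h>0$ it is therefore a polynomial in $\log h$ whose coefficients are convergent Puiseux series. Since translation is continuous in $L^1$, $\varrho(h)\to0$. So only positive powers of $h$ occur, and $\varrho(h)\le Ch^\ep$.
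\end{proof}

\section{Dissipative Structure and A Priori Bounds}\label{sec:apriori}

Disintegrate $2\,d\mu=d\nu^H_k\,dk=d\nu^L_{k_1}dk_1$. On radial integrands, $d\nu^H_k=x^{1-n}W\,dx_1d\eta$ and $d\nu^L_{k_1}=x_1^{1-n}W\,dx\,d\eta$. The bracket in \eqref{WKE} equals $\mathsf h_f+\mathsf l_f$, where
\[\mathsf h_f=f_1f_2(f_3-f),\qquad\mathsf l_f=ff_3(f_2-f_1).\]
By symmetry,
\begin{equation}\label{eq:weak}
\int\phi\,\Qc[f]\,dk=\int(\mathsf h_f+\mathsf l_f)(\phi+\phi_1-\phi_2-\phi_3)\,d\mu .
\end{equation}
Equivalently, $\Qc[f]=\Dc^Hf+\Dc^Lf+Vf$ with $V=V^H+V^L$ and
\begin{align*}
\Dc^Hh(k)&=\int f_1f_2(h_3-h)\,d\nu^H_k,& V^H(k)&=\int f_3(f_2-f_1)\,d\nu^H_k,\\
\Dc^Lh(k_1)&=\int ff_3(h_2-h_1)\,d\nu^L_{k_1},& V^L(k_1)&=\int f_2(f_3-f)\,d\nu^L_{k_1}.
\end{align*}
Both $\Dc^H$ and $\Dc^L$ are symmetric jump operators. By \eqref{eq:kin}, a jump changes $\omega$ by a factor of at most $4$. The rate that governs our estimates is
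\[
\Ac(f)=\sup_k\int\Big(f_1f_2\frac{\eta^2}{\omega^2}+f_3(f_1+f_2)\Big)d\nu^H_k+\sup_{k_1}\int(ff_2+f_2f_3+ff_3)\,d\nu^L_{k_1},
\]
with essential suprema. In particular $|V|\le\Ac(f)$. Everything in this section also holds, uniformly in $N$, for the \emph{truncated equation}, in which $\mu$ is restricted to $\max_j|k_j|\le N$.

\begin{lem}\label{lem:rates}
If $f\ge0$ is radial, then $\Ac(f)\le C\|f\|_*^2$. For any $f\ge0$ and $\sigma>s_c$,
\[\Ac(f)\le C\|f\|_{\infty,\sigma}^2,\qquad\int f_1f_2\,d\nu_k^H\le C|k|^2\|f\|_{\infty,\sigma}^2 .\]
Hence each of the four terms of $\Qc[f]$ is at most $C\|f\|_{\infty,\sigma}^3\jk^{2-\sigma}$ in absolute value.
\end{lem}

\begin{proof}
Let $f=F(\omega)$, so that $\|f\|_*^2=c_d\int x^{2n+10}F^2dx$. Since $z\sim|\eta|x/x_1^2$,
\begin{equation}\label{eq:logint}
\int_{z\le1}\log^j(2/z)\,d\eta\lesssim x_1^2/x\qquad(j=1,2).
\end{equation}
This holds with either of $x,x_3$ and either of $x_1,x_2$ held fixed. Proposition~\ref{prop:W}(1) and $2F_1F_2\le F_1^2+F_2^2$ give $\int f_1f_2\,d\nu^H_k\lesssim x^4\int x_1^{2n+6}F_1^2dx_1$. With the extra factor $\eta^2/x^2\lesssim x_1^4/x^4$, the bound becomes $\|f\|_*^2$.

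By Cauchy--Schwarz and \eqref{eq:logint}, $\int F_j\log(2/z)\,d\eta\lesssim x_1x^{-1/2}x_j^{-n-5}\|f\|_*$ whenever $x_j$ varies with $\eta$. So the other terms of $\Ac(f)$ are bounded by constant multiples of
\[\|f\|_*\,x^{-n-1/2}\int_0^{Cx}w^{2n+5}F(w)\,dw\qquad\text{and}\qquad\|f\|_*\,x_1\int_{cx_1}^\infty w^{n+7/2}F(w)\,dw.\]
Both are at most $C\|f\|_*^2$, again by Cauchy--Schwarz. For general $f$, compare with the radial function $\jk^{-\sigma}$.
\end{proof}

\begin{lem}\label{lem:L3}
For $f,h\ge0$,
\[\int f_1f_2h_3\,d\nu^H_k\le C\min\big\{\jk^2\|f\|_{\infty,s_c}^2,\ \jk^{2d+6}\|f\|_\infty^2\big\}\,\|h\|_{L^3(|k|/4\le|k_3|\le4|k|)}.\]
\end{lem}

\begin{proof}
Fix $k$ and $q\ne0$, and restrict to $|k_1|\sim\ell$ with $\ell$ dyadic. The gradient of $\Omega$ in $k_1$ is $\nabla\omega(k_1)-\nabla\omega(k_1-q)$. Its size is at least $c|q|\ell^{-3/2}$, because $\nabla\omega$ is a homogeneous diffeomorphism of $\R^d\setminus\{0\}$. The set $\Omega=0$ is a semialgebraic hypersurface of bounded degree, so its area in this region is $O(\ell^{d-1})$ by Crofton's formula. By the coarea formula, the density of $q$ under $f_1f_2\,d\nu^H_k$ is at most
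\[C|k|^2\sum_{\ell\lesssim|k|}\ell^{d+9/2}|q|^{-1}\mathbf 1_{|q|\lesssim\ell}\,\sup_{|k'|\sim\ell}f(k')^2 .\]
Its $L^{3/2}$ norm is at most $C|k|^2\sum_{\ell\lesssim|k|}\ell^{5d/3+7/2}\sup_{|k'|\sim\ell}f(k')^2$. H\"older's inequality gives both bounds.
\end{proof}

\begin{prop}\label{prop:apriori}
Let $f$ be a solution and $\tau(t)=\int_0^t\Ac(f)$.
\begin{enumerate}
\item Let $1<p<\infty$ and $\sigma\ge0$, and let $w=\jk^\sigma$ or $w=|k|^\sigma$. Then $\|wf(t)\|_p\le e^{C\tau(t)}\|wf_0\|_p$. Also $\|f(t)\|_\infty\le e^{\tau(t)}\|f_0\|_\infty$.
\item For $0\le\sigma<s$, $\|f(t)\|_{\infty,\sigma}\le C(1+t\|f_0\|_\infty^2)e^{C\tau(t)}\|f_0\|_{\infty,s}$.
\item If $f_0\in L^\infty_\sigma\cap L^3_{\sigma+2}$, then $\|f(t)\|_{\infty,\sigma}$ is locally bounded.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Replace $w$ by $\min(w,N)$, so that all integrals converge absolutely, and let $N\to\infty$ at the end. Test the equation with $w^pf^{p-1}$ and symmetrize. Consider a jump between two points where $f$ takes values $a\le b$ and $w^p$ takes values $\rho,\rho'$. Since $b^{p-1}-a^{p-1}\ge c_pb^{p-2}(b-a)$, it contributes
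\[(b-a)(\rho a^{p-1}-\rho'b^{p-1})\le-c_p\rho\,b^{p-2}(b-a)^2+|\rho-\rho'|\,b^{p-1}(b-a)\le C\frac{(\rho-\rho')^2}{\rho}\,b^p .\]
Here $\rho\sim\rho'$, and $|\rho-\rho'|\lesssim\rho|\eta|/\omega$ for the jumps of $\Dc^H$. Thus $\frac d{dt}\|wf\|_p^p\le C\Ac(f)\|wf\|_p^p$. For $w=1$ the jumps contribute a nonpositive amount, so $\|f(t)\|_p\le e^{\tau}\|f_0\|_p$. Let $p\to\infty$.

(2) Choose $\sigma<\sigma'<s$, and $p\ge3$ with $(\sigma'-\sigma)p\ge3(2d+6)$ and $(s-\sigma')p>d$. Fix $T$. Put $w=\min(\jk,N)^\sigma$, $g=wf$, and
\[\lambda=\|f_0\|_{\infty,\sigma}+\sup_{t\le T}\|f(t)\|_{p,\sigma'}\le Ce^{C\tau(T)}\|f_0\|_{\infty,s}.\]
With $C_1=4^\sigma$ we have $wf_3\le C_1g_3\le C_1\lambda+C_1\lambda(g_3/\lambda)^{p/3}$. The $L^3$ norm of $(g/\lambda)^{p/3}$ on $\{|k_3|\sim|k|\}$ is at most $C\jk^{-(\sigma'-\sigma)p/3}$. Wherever $g>C_1\lambda$, the second bound of Lemma~\ref{lem:L3} therefore gives
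\[\partial_tg\le C\lambda\|f\|_\infty^2+C\Ac(f)\|g\|_\infty .\]
Hence $\|g(t)\|_\infty\le C_1\lambda+C\int_0^t\big(\lambda\|f\|_\infty^2+\Ac(f)\|g\|_\infty\big)$. Apply Gr\"onwall's lemma and (1), and let $N\to\infty$.

(3) Repeat this argument with $p=3$, $\sigma'=\sigma+2$ and the first bound of Lemma~\ref{lem:L3}.
\end{proof}

\begin{prop}\label{prop:stab}
Let $\sigma>s_c$ and $G=\jk^{-\sigma}$. Suppose that $0\le f,g\le MG$, $\partial_tf=\Qc[f]$ and $\partial_tg=\Qc[g]+\mathcal S$ with $\mathcal S\in L^1_{t,k}$. Then
\[\Hc(f(t),g(t))\le Ce^{CM^2t}\Big(\Hc(f_0,g_0)+\int_0^t\|\mathcal S\|_1\Big).\]
\end{prop}

\begin{proof}
By \eqref{eq:scaling} with $\lambda=1$ we may take $M=1$. Put $h=f-g$, $m=f+g$, $\theta=h/m$ (zero where $m=0$) and $E=\theta^2m$. We differentiate
\[\mathcal F=\int\big(E+h^2/G\big)\,dk,\qquad\text{which satisfies}\qquad\Hc\le\mathcal F\le3\Hc.\]
Almost everywhere $\partial_tE=2\theta\,\partial_th-\theta^2\partial_tm$. So the source contributes at most $C\|\mathcal S\|_1$, and we apply \eqref{eq:weak} to the rest. Call an integrand \emph{harmless} if it is bounded above by a constant times
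\[GG_1(E+E_1+E_2+E_3)+G_1^2(\eta/\omega)^2(E+E_3).\]
Since $G\sim G_3\lesssim G_1\sim G_2$, the $\mu$-integral of this expression is at most $C\Ac(G)\Hc\le C\Hc$.

\emph{The terms containing $\mathsf h$.} Write $f_1f_2=J(1+\vartheta)$ and $g_1g_2=J(1-\vartheta)$. Put $h'=h_3-h$ and $m'=m_3-m$. Then
\[\mathsf h_f-\mathsf h_g=J(h'+\vartheta m'),\qquad\mathsf h_f+\mathsf h_g=J(m'+\vartheta h').\]
Because $(a-b)^2/(a+b)\sim(\sqrt a-\sqrt b)^2$, we have $J(\vartheta^2+\theta_1^2+\theta_2^2)\lesssim G_1(E_1+E_2)$. So $\mathsf K:=JG(\vartheta^2+\theta_1^2+\theta_2^2)$ is harmless.

Using $2h'-(\theta+\theta_3)m'=(\theta_3-\theta)(m+m_3)$, the contribution to $\int\partial_tE$ at $k,k_3$ is
\begin{equation}\label{eq:jump}
-J(m+m_3)(\theta_3-\theta)^2-J\vartheta(\theta_3-\theta)\big(2m'-(\theta+\theta_3)h'\big)\le4J\vartheta^2(m+m_3)\le C\mathsf K.
\end{equation}
The contribution at $k_1,k_2$ is
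\[2J(h'+\vartheta m')(\theta_1-\theta_2)-J(m'+\vartheta h')(\theta_1^2-\theta_2^2)\le Jh'^2/G+C\mathsf K.\]
The contribution to $\int\partial_t(h^2/G)$ is
\[2J(h'+\vartheta m')\Big(-\frac{h'}G+O\Big(\frac{|\eta|}\omega\frac{|h_3|}G+|\theta_1|+|\theta_2|\Big)\Big)\le-Jh'^2/G+C\mathsf K+CJ\frac{\eta^2}{\omega^2}E_3.\]
The terms $\pm Jh'^2/G$ cancel, so the sum is harmless.

\emph{The terms containing $\mathsf l$.} The contribution to $\int\partial_tE$ at $k_1,k_2$ is \eqref{eq:jump} with the long and short pairs exchanged. It is at most $CGG_1(E+E_3)$. The contribution at $k,k_3$ is at most $Cm\,m_3\sum_{i=1,2}m_i(\theta^2+\theta_3^2+\theta_i^2)$. The contribution to $\int\partial_t(h^2/G)$ is at most $CG^2G_1\sum_jh_j^2/G_j^2$. All three are harmless.

Hence $\mathcal F'\le C\mathcal F+C\|\mathcal S\|_1$, and the proposition follows.
\end{proof}

\section{Transport of an Isotropic Spectrum}\label{sec:transport}

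In this section $f(t,k)=F(t,\omega)$ is a nonzero radial solution that conserves action and energy.

\subsection{The diffusivity}
Define $\Phi(\xi)=x^{n+6}F(x)$ for $\xi=1/x>0$, and $\Phi(\xi)=0$ for $\xi\le0$. Then $\Phi\,|d\xi|=x^{n+4}F\,dx$. Let $\gamma=\int_0^1\Theta$. With the unitary Fourier transform, put
\[
A(y)=\gamma\int\frac{|\hat\Phi(\zeta)|^2}{1+e^{-2y}\zeta^2}\,d\zeta=\frac\gamma2\iint e^ye^{-e^y|\xi-\xi'|}\,\Phi(\xi)\Phi(\xi')\,d\xi\,d\xi' .
\]
This increases to $A_\infty=\gamma\|\Phi\|_2^2=c\|f\|_*^2$ as $y\to\infty$. We write $A(t,y)$ to show the time, and $A[\Phi]$ to show the profile. For large $y$ set
\[\Delta(y)=A(y)-A(y-2\log y).\]
Let $\mathsf N=\int x^{n-1}F\,dx$, $\mathsf E=\int x^nF\,dx$ and $x_0=\mathsf E/(2\mathsf N)$. At least half of the energy lies in $x\ge x_0$, so $\int_0^{1/x_0}\Phi\ge x_0^4\mathsf E/2$. Hence there is $a_0>0$, depending only on $d$, $\mathsf N$ and $\mathsf E$, such that
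\begin{equation}\label{eq:a0}
A(t,y)\ge a_0\qquad\text{for all $t$ and all $y\ge0$}.
\end{equation}
Let $d\pi=\Phi(\xi)\Phi(\xi')\mathbf 1_{\xi<\xi'}\,d\xi\,d\xi'$. The next lemma is proved in the Appendix.

\begin{lem}\label{lem:A}
Let $\Phi\ge0$ be in $L^2$ and vanish for $\xi\le0$. Let $x=e^y$ and fix $\rho>0$.
\begin{enumerate}
\item $|A''|\le2A'$. Hence, for large $y$, $A'(y')+|A(y')-A(y)|\le C_\rho\Delta(y)$ whenever $|y'-y|\le\rho$.
\item For even $\Psi\in C_c^\infty$, $\big|\int x\Psi(x(\xi'-\xi))\,d\pi-\gamma^{-1}A(y)\int_0^\infty\Psi\big|\le C_\Psi A'(y)$.
\item $x\,\pi\{x(\xi'-\xi)\le\rho\}\sim_\rho A(y)$. Also $x\big(\int_0^{\lambda/x}\Phi\big)^2\le C\lambda A(y)$ for $\lambda\ge1$.
\item $x\big(\int_0^{\lambda/x}\Phi\big)^2\le C\lambda^3A'(y)$ for $\lambda\ge1$.
\item For large $y$, $x\,\pi\{\xi\le y/x,\ x(\xi'-\xi)\le\rho\}\le C_\rho\Delta(y)$.
\end{enumerate}
\end{lem}

A pair $\xi<\xi'$ represents long waves with $x_1=1/\xi$ and $x_2=1/\xi'$. It drives jumps between $x-\eta$ and $x$, where $\eta=x_1-x_2>0$. Precisely,
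\begin{equation}\label{eq:DH}
\int\phi\,\Dc^Hh\;x^{n-1}dx=\iint\frac{x^{n+1}a}{\eta^2}\big(h(x)-h(x-\eta)\big)\big(\phi(x-\eta)-\phi(x)\big)\,d\pi\,dx,
\end{equation}
where $a=x^{-n-1}\eta^2(x_1x_2)^{-n-4}\,W(x-\eta,x_1,\eta)$. By Proposition~\ref{prop:W}(1),(2),
\begin{equation}\label{eq:a}
a\le Cx\mathbf 1_{x(\xi'-\xi)\le C},\qquad\big|a-x\Theta(x(\xi'-\xi))\big|\le o(1)\,x\mathbf 1_{x(\xi'-\xi)\le2}\quad\text{uniformly as }x\xi\to\infty.
\end{equation}

\subsection{The moving window}
Let $\vs_0(u)=c(1+u)(1-u)^2$ on $[-1,1]$ and $\vs_0=0$ elsewhere, with $\int\vs_0^2=1$. The window with centre $y$ and half-width $b$ is
\[\vs=b^{-1/2}\vs_0\big((\log x-y)/b\big),\qquad\chi=\vs^2.\]
We measure the smallness of $F$ in the window by
\[S(t;y,b)=\int\chi\,\log_+\frac1{F(t,x)}\,\frac{dx}x .\]
By Jensen's inequality and conservation of energy, for $b$ in a compact subset of $(0,\infty)$,
\begin{equation}\label{eq:Slow}
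S(t;y,b)\ge-\log\int\chi F\,\frac{dx}{x}\ge(n+1)y-C.
\end{equation}

\begin{prop}\label{prop:window}
There is $B=B(d)\ge2$ with the following property. Suppose that $F$ is bounded below by a positive constant on each compact subset of $[t_1,t_2]\times[x_*,\infty)$. For every $R\ge1$ there are $C_R$ and $y_R$, depending only on $d,R,x_*$, such that the following holds. Let $y(t)\ge y_R$ be Lipschitz with $v=\dot y\ge0$. Assume that, at almost every time with $v>0$,
\begin{equation}\label{eq:hyp}
v\le R\,A(t,y),\qquad A(t,y+\log y)\le R\,A(t,y-2\log y).
\end{equation}
Then for each $b_1\in[B+1,B+2]$ there is $b_2\in[b_1-1,b_1]$ such that
\[S(t_2;y(t_2),b_2)\le2S(t_1;y(t_1),b_1)+\int_{t_1}^{t_2}\Big[\Big(1+\frac1{2n}\Big)\frac{(v+nA)^2}{4A}+C_R\Delta\Big]dt .\]
Here $A$ and $\Delta$ are evaluated at $(t,y(t))$.
\end{prop}

\begin{proof}
Fix a small $\ep>0$ depending only on $d$. We choose $B=B(\ep)$ in Step 3, and constants may depend on it. The half-width $b(t)\in[B,B+2]$ is chosen in Step 4. Put $X=e^{y(t)}$ and $I=\{x:|\log x-y|\le B+5\}$. Every jump that touches the window has both ends in $I$. The symbol $o(1)$ refers to $y\to\infty$ with $R$ fixed.

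\emph{Step 1: the far pairs.} Call $(\xi,\xi')$ \emph{far} if $\xi\ge y/X$, and \emph{near} otherwise. Far pairs with $X(\xi'-\xi)\le C$ satisfy $\eta/X\le Cy^{-2}$.

Let $\delta=\delta(R)\in(0,\frac12)$ be chosen below. Take even $0\le\Theta_\pm\in C_c^\infty$ with $|\int_0^\infty\Theta_\pm-\gamma|\le\ep\gamma$, such that
\[\Theta_+>\Theta\ \text{on }[-2,2],\qquad\Theta_-<\Theta\ \text{on }\operatorname{supp}\Theta_-,\qquad\Theta_->0\ \text{on }[\delta,\tfrac12].\]
Put $a_\pm=x\Theta_\pm(x(\xi'-\xi))$ and $A_\pm(x)=\int_{\rm far}a_\pm\,d\pi$. By \eqref{eq:a}, $a_-\le a\le a_+$ for far pairs and $x\in I$, once $y$ is large. Lemma~\ref{lem:A}(1),(2),(5) gives
\begin{equation}\label{eq:Apm}
A_+\le(1+\ep)A+C_R\Delta,\qquad A_-\ge(1-\ep)A-C_R\Delta\qquad\text{on }I.
\end{equation}
We claim that
\begin{equation}\label{eq:nondeg}
A_-\ge c_RA\quad\text{on $I$ whenever }v>0.
\end{equation}
Let $A^\sharp=A(y+\log y)$, and split $\Phi=\Phi_{\rm near}+\Phi_{\rm far}$ at $\xi=y/X$. By Lemma~\ref{lem:A}(3),
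\[A[\Phi_{\rm near}](y-2\log y)\le CXy^{-2}\Big(\int\Phi_{\rm near}\Big)^2\le CA^\sharp/y.\]
Since $A[\cdot]^{1/2}$ is a norm, \eqref{eq:hyp} gives $A[\Phi_{\rm far}](y-2\log y)\ge A^\sharp/(4R)$ for large $y$. For $x\in I$, monotonicity of $A$ and Lemma~\ref{lem:A}(3) now yield
\[x\,\pi\{\text{far},\ x(\xi'-\xi)\le\tfrac12\}\ge cA^\sharp/R,\qquad x\,\pi\{x(\xi'-\xi)\le\delta\}\le C\delta A(\log(x/\delta))\le C\delta A^\sharp.\]
Here $c$ and $C$ do not depend on $\delta$. Taking $\delta=c/(2CR)$ proves \eqref{eq:nondeg}.

\emph{Step 2: the error terms.} Let $\bar F=\min(F,1)$ and $Z=-\log\bar F\ge0$. For almost every $t$,
\[\partial_tZ\le-\frac{\Dc^H\bar F+\Dc^L\bar F}{\bar F}+V_-,\qquad V_-=\int f_3f_1\,d\nu^H+\int f_2f\,d\nu^L .\]
Multiply by $\phi\,x^{n-1}$, where $\phi=\chi x^{-n}$, then integrate and symmetrize. A jump between two points with weights $\phi,\phi'$ and with $u=Z-Z'$ contributes its rate times the left side of
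\begin{equation}\label{eq:elem}
-\phi(e^u-1)-\phi'(e^{-u}-1)\le\beta\sqrt{\phi\phi'}\,u+\Big(\big|\sqrt\phi-\sqrt{\phi'}\big|+\frac\beta4\big(\sqrt\phi+\sqrt{\phi'}\big)\Big)^2 .
\end{equation}
This inequality holds for all $\beta\ge0$. It is clear if $\phi\phi'=0$. Otherwise put $e^l=\sqrt{\phi/\phi'}$. The left side equals $(\sqrt\phi-\sqrt{\phi'})^2-2\sqrt{\phi\phi'}(\cosh(u+l)-1)$. Now use $2(\cosh w-1)\ge-\beta w-\beta^2/4$ and $2\sqrt{\phi\phi'}\,|l|\le|\phi-\phi'|$.

For $\Dc^L$ and for the near pairs take $\beta=0$, so that the right side of \eqref{eq:elem} is $O(X^{-n}\eta^2/X^2)$. By \eqref{eq:DH}, \eqref{eq:a} and Lemma~\ref{lem:A}(5), the near pairs contribute $O(\Delta)$. By Proposition~\ref{prop:W}(1) and \eqref{eq:logint}, the contributions of $\Dc^L$ and of the two parts of $V_-$ are bounded by constant multiples of
\begin{align*}
X^{n+7}\iint_{x\sim x_3\gtrsim X}x^{n+2}FF_3\,dx\,dx_3&\lesssim X\Big(\int_0^{C/X}\Phi\Big)^2,\\
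X^3\iint_{x_1\lesssim X\sim x_3}x_1^{2n+6}F_1F_3\,dx_1dx_3&\lesssim X\Big(\int_0^{C/X}\Phi\Big)\int_{c/X}^\infty(X\xi)^{-n-2}\Phi\,d\xi,\\
X^{n+6}\iint_{x_2\sim X\lesssim x}x^{n+3}FF_2\,dx\,dx_2&\lesssim X\Big(\int_0^{C/X}\Phi\Big)^2 .
\end{align*}
Each of these is $O(A'(y))=O(\Delta)$ by Lemma~\ref{lem:A}(4), summed dyadically in the second line.

\emph{Step 3: the cost of the far pairs.} For a far pair and $x\in I$, put $\Xi(x)=v\,a_-(x)/A_-(x)$. Put $\Xi=0$ if $v=0$. By \eqref{eq:nondeg} and Lemma~\ref{lem:A}(3),
\begin{equation}\label{eq:Xi}
\int_{\rm far}\Xi(x)\,d\pi=v,\qquad\int_{\rm far}\sup_I|X^j\partial_x^j\Xi|\,d\pi\le C_Rv\quad(j=0,1,2).
\end{equation}
Apply \eqref{eq:elem} to the jump from $x-\eta$ (unprimed) to $x$ (primed), with
\[\beta=\frac\Xi a\,\frac\eta x\Big(1-\frac\eta x\Big)^{n/2}\le\theta\,\frac\eta x,\qquad\theta:=\frac v{\inf_IA_-}.\]
Here $\beta=0$ where $a=0$, and $\theta=0$ if $v=0$. We have $|x\partial_x\vs|\le C_1B^{-3/2}$ with an absolute constant $C_1$. So the squares in \eqref{eq:elem} contribute at most
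\[\int_IA_+\Big(\frac{n+\theta}2\,\vs+C_1B^{-3/2}+(1+\theta)o(1)\Big)^2\frac{dx}x\le(1+\ep)\frac{(n+\theta)^2}4\sup_IA_+ .\]
The last inequality holds for $B=B(\ep)$ large and then $y$ large, since $\int\vs^2dx/x=1$.

If $C_R\Delta\le\ep A$, then \eqref{eq:Apm} bounds this by $(1+10\ep)(v+nA)^2/(4A)$. Otherwise $A\lesssim_R\Delta$. Since $\theta\lesssim_R1$ by \eqref{eq:hyp} and \eqref{eq:nondeg}, the bound is then $O_R(\Delta)$.

\emph{Step 4: transport.} By the choice of $\beta$, the linear terms in \eqref{eq:elem} contribute
\begin{multline*}
\iint_{\rm far}\frac{\Xi(x)\vs(x-\eta)\vs(x)}\eta\big(Z(x-\eta)-Z(x)\big)\,d\pi\,dx\\
=\int Z(x)\vs(x)\int_{\rm far}\frac{\vs(x+\eta)\Xi(x+\eta)-\vs(x-\eta)\Xi(x)}\eta\,d\pi\,dx .
\end{multline*}
Let $h=\eta/x$ and $\varpi=\vs+|x\partial_x\vs|$. Where $\vs(x)>0$, we claim that
\begin{equation}\label{eq:profile}
\vs(x+\eta)-\vs(x-\eta)\le2\eta\,\partial_x\vs+Ch^2\varpi,\qquad|\vs(x+\eta)-\vs(x)|\le Ch\varpi .
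\end{equation}
Let $r$ be the distance from $\log x$ to the right end of the window. Then $\varpi\sim r$, and $|x\partial_x\vs|\lesssim r$ to the right of $x$. This gives the second bound. For the first, let $P$ be the cubic in $\log x$ that equals $\vs$ on the window. It is negative to the left of the window and positive to the right. Hence
\[\vs(x+\eta)-\vs(x-\eta)\le P(x+\eta)-P(x-\eta)=2\eta\,\partial_x\vs+O(h^3).\]
This suffices if $r\ge h/2$. If $r<h/2$, then $\vs(x+\eta)=0\le P(x+\eta)-ch^2$, which absorbs the term $O(h^3)$.

Write the numerator above as
\[[\vs(x+\eta)-\vs(x-\eta)]\,\Xi(x)+\vs(x+\eta)\,[\Xi(x+\eta)-\Xi(x)].\]
Use \eqref{eq:profile}, \eqref{eq:Xi}, the identity $\int_{\rm far}\partial_x\Xi\,d\pi=0$, and the bounds $h\le Cy^{-2}$ and $Z\ge0$. With $\chi'=x\partial_x\chi$, the linear terms are at most
\[\int Z\,\big(v\chi'+C_Rvy^{-2}(\chi+|\chi'|)\big)\frac{dx}x .\]
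We now let the window shrink, $\dot b=-C_R'vy^{-2}$. Then
\[\partial_t\chi=-v\chi'+\frac{|\dot b|}b\big(\chi+(\log x-y)\chi'\big),\qquad(\log x-y)\chi'\le-|\chi'|+C\chi .\]
So the terms $v\chi'$ cancel, and for $C'_R$ large the term with $|\chi'|$ is absorbed. After enlarging $C_R$,
\[\frac d{dt}S(t;y(t),b(t))\le C_Rvy^{-2}S+(1+10\ep)\frac{(v+nA)^2}{4A}+C_R\Delta .\]
Since $\int vy^{-2}dt\le1/y_R$, the half-width decreases by at most $1$ when $y_R$ is large. Gr\"onwall's lemma finishes the proof.
\end{proof}

\subsection{A lower bound at high frequency}
To start the window we need $S\lesssim y$. Under hypothesis (a) this comes from the following two lemmas, proved in the Appendix.

\begin{lem}\label{lem:pos}
There is $x_*>0$ such that $F$ is bounded below by a positive constant on every compact subset of $(0,T^*)\times[x_*,\infty)$.
\end{lem}

\begin{lem}\label{lem:reg}
Under hypothesis {\rm(a)} of Theorem~\ref{thm:BU} there are $C,c>0$ such that
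\[A_\infty(t)-A(t,y)\le C\exp\Big(C\int_0^tA_\infty-cy\Big)\qquad\text{for all }t<T^*,\ y\ge0.\]
\end{lem}

\begin{prop}\label{prop:seed}
Under the hypotheses of Theorem~\ref{thm:BU} there are $t_0\in[0,T^*)$ and $\lambda,Y_1>0$ with the following property. Let $Y\ge Y_1$ and $T<T^*$ satisfy $\int_{t_0}^TA_\infty\ge Y$. Then there is $t_Y\in[t_0,T]$ with $\int_{t_0}^{t_Y}A_\infty\le Y$ such that, for every $y_0\in[2Y,3Y]$,
\[S(t_Y;y_0,b)\le\lambda Y\quad\text{for some }b\in[B+1,B+2].\]
Moreover, for some $x_*$, $F$ is bounded below on compact subsets of $[t_0,T^*)\times[x_*,\infty)$.
\end{prop}

\begin{proof}
Under (b), take $t_Y=t_0=0$. The lower bound persists because the loss rate is locally bounded, by Lemma~\ref{lem:rates}.

Under (a), fix any $t_0\in(0,T^*)$ and put $\tau(t)=\int_{t_0}^tA_\infty$. By Lemma~\ref{lem:reg} and \eqref{eq:a0}, there are $\lambda_0\ge1$ and $y_*$ such that
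\[A(t,y-2\log y)\ge\tfrac12A_\infty(t)\qquad\text{for }t\ge t_0,\quad y\ge y_*+\lambda_0\tau(t).\]
Take $R=6\lambda_0$, increase $y_*$ so that $y_*\ge y_R$, and set $Y_1=y_*$. Define $t_Y$ by $\tau(t_Y)=Y/\lambda_0$. The path $y(t)=y_*+\lambda'\tau(t)$ reaches $y_0$ at time $t_Y$ for some $\lambda'\in[\lambda_0,3\lambda_0]$. It satisfies \eqref{eq:hyp}. By Lemma~\ref{lem:pos} and Proposition~\ref{prop:window},
\[S(t_Y;y_0,b)\le2S(t_0;y_*,B+2)+C\tau(t_Y)\le\lambda Y .\qedhere\]
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:LWP}]
Fix $s_c<\sigma<s$. By Lemma~\ref{lem:rates}, the truncated collision operator comes from a bounded trilinear map on $L^\infty_\sigma$. So the truncated equation has a local solution $f^N$. It is nonnegative: solve first with the two gain terms evaluated at $\max(f,0)$, and note that the loss terms contain the factor $f$. By Proposition~\ref{prop:apriori}(2), Lemma~\ref{lem:rates} and a continuity argument, $\|f^N\|_{\infty,\sigma}\le C\|f_0\|_{\infty,s}$ on $[0,c\|f_0\|_{\infty,s}^{-2}]$, uniformly in $N$.

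For $N'>N$, the function $f^{N'}$ solves the $N$-truncated equation with a source whose $L^1$ norm is at most $C\int_{|k|\ge N/4}\jk^{2-\sigma}dk$. This tends to zero. By Proposition~\ref{prop:stab}, $f^N$ converges in $C_tL^1$, and by dominated convergence the limit is a solution. Proposition~\ref{prop:stab} also gives uniqueness and (3). In particular, radial data give radial solutions.

By Proposition~\ref{prop:apriori}, the maximal solution is locally bounded in $L^\infty_\sigma$ for every $\sigma<s$, and (2) holds. By Lemma~\ref{lem:rates} it is locally Lipschitz in time with values in $L^\infty_{\sigma-2}$. Interpolation gives continuity in $L^\infty_\sigma$ for all $\sigma<s$, so $\Qc[f]$ is continuous in $L^1$. The conservation laws hold for $f^N$ by \eqref{eq:weak}, and they pass to the limit because $\sigma>d+1$. This proves (1).

If $T^*<\infty$, then $\int_0^{T^*}\Ac(f)=\infty$. Otherwise Proposition~\ref{prop:apriori}(2) would let us continue the solution. With Lemma~\ref{lem:rates}, this proves the first part of (4). For radial data fix $t'$ and put $\tau(t)=\int_{t'}^t\|f\|_*^2$. Then $\tau(T^*)=\infty$, while Proposition~\ref{prop:apriori}(1) gives $\dot\tau\le\|f(t')\|_*^2e^{C\tau}$. Integrating, $1\le C\|f(t')\|_*^2(T^*-t')$.
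\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BU}]
Take $t_0$ and $\lambda$ from Proposition~\ref{prop:seed}, and set
\[C_0=4\lambda+4,\qquad K=C_0+2,\qquad R=2(n+1)^2KC_0 .\]
Fix $T\in(t_0,T^*)$ and put $\mathcal T(Y)=\int_{t_0}^TA(t,Y)\,dt$. We claim that there is $Y_0$, independent of $T$, such that
\begin{equation}\label{eq:step}
Y\ge Y_0\ \text{ and }\ \mathcal T(Y)\ge KY\quad\Longrightarrow\quad\mathcal T(2C_0Y)\ge K\cdot2C_0Y .
\end{equation}
Suppose that $Y$ is large, $\mathcal T(Y)\ge KY$ and $\mathcal T(2C_0Y)<2KC_0Y$. Write $\bar A(t)=A(t,2C_0Y)$. By the choice of $R$,
\begin{equation}\label{eq:budget}
\frac{n(n+1)}R\int_{t_0}^T\bar A\,dt\le Y.
\end{equation}
For $y_0\in[2Y,3Y]$, let $y(t;y_0)$ solve
\[\dot y=v(t,y):=n\big(A(t,y-2\log y)-\bar A(t)/R\big)_+,\qquad y(t_Y)=y_0.\]
The field $v$ is continuous in $t$, and Lipschitz and nondecreasing in $y$. Since $y-2\log y\ge Y$,
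\[\int_{t_Y}^Tv\,dt\ge n(KY-Y)-Y\ge C_0Y.\]
So each path reaches $C_0Y$ at some time $t(y_0)\le T$. Up to that time it satisfies \eqref{eq:hyp}, because $v>0$ implies $R\,A(t,y-2\log y)>\bar A\ge A(t,y+\log y)$.

Since $v$ is nondecreasing in $y$, the flow does not decrease distances. Therefore
\[\frac1Y\int_{2Y}^{3Y}\!\int_{t_Y}^{t(y_0)}\Delta(t,y(t;y_0))\,dt\,dy_0\le\frac1Y\int_{t_0}^T\!\int_{2Y}^{C_0Y}\Delta(t,y)\,dy\,dt\le\frac{2\log(C_0Y)}Y\,\mathcal T(C_0Y).\]
The right side is at most $4KC_0\log(C_0Y)$. Choose $y_0$ whose path satisfies $\int\Delta\,dt\le4KC_0\log(C_0Y)$. Along it $v\le nA\le v+n\bar A/R+n\Delta$, so
\[\Big(1+\frac1{2n}\Big)\frac{(v+nA)^2}{4A}\le\Big(n+\frac12\Big)nA\le\Big(n+\frac12\Big)\Big(v+\frac{n\bar A}R+n\Delta\Big).\]
Combining \eqref{eq:Slow}, Propositions~\ref{prop:window} and~\ref{prop:seed}, and \eqref{eq:budget}, we obtain
\[(n+1)C_0Y-C\le2\lambda Y+\Big(n+\frac12\Big)C_0Y+Y+C\log Y,\]
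with $C$ independent of $T$ and $Y$. Since $C_0/2=2\lambda+2$, this says $Y\le C+C\log Y$, which fails for large $Y$. This proves \eqref{eq:step}.

If $\mathcal T(Y_0)\ge KY_0$, iterating \eqref{eq:step} would make $\mathcal T$ unbounded. But $\mathcal T\le\int_{t_0}^TA_\infty<\infty$, because $T<T^*$. Hence, by \eqref{eq:a0},
\[a_0(T-t_0)\le\mathcal T(Y_0)<KY_0 .\]
As $T<T^*$ was arbitrary, $T^*\le t_0+KY_0/a_0<\infty$. The last assertion follows from Theorem~\ref{thm:LWP}(4).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
Take a nonzero smooth radial $f_0\ge0$ supported in $1\le|k|\le2$. Its lifespan $T^*$ is finite. For $\lambda\ge1$, the rescaled datum in \eqref{eq:scaling} has lifespan $T^*/a^2$ and $L^\infty_s$ norm at most $Ca\lambda^{s-s_c}$. Choose first $a$ and then $\lambda$ large.
\end{proof}

\appendix
\section{Auxiliary Estimates}

\begin{proof}[Proof of Lemma~\ref{lem:A}]
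We have
\[A'(y)=2\gamma\int\frac{\zeta^2/x^2}{(1+\zeta^2/x^2)^2}\,|\hat\Phi|^2d\zeta .\]
The multiplier has logarithmic derivative in $y$ between $-2$ and $2$, which gives (1). Statement (2) follows from Plancherel's theorem and the bound $|\hat\Psi(\zeta)-\hat\Psi(0)/(1+\zeta^2)|\le C_\Psi\zeta^2/(1+\zeta^2)^2$.

Let $m_j=\int_{j/x}^{(j+1)/x}\Phi$. Both $A(y)$ and $x\,\pi\{x(\xi'-\xi)\le\rho\}$ are comparable to $x\sum m_j^2$. The upper bounds follow from $2m_jm_l\le m_j^2+m_l^2$. The lower bounds come from the diagonal cells, subdivided if $\rho<1$. Together with Cauchy--Schwarz, this gives (3).

Let $g_x=\Phi*(x^2\xi e^{-x\xi}\mathbf 1_{\xi>0})$, so that $\hat g_x=\hat\Phi/(1+i\zeta/x)^2$. Then $g_x(0)=0$ and $\|g_x'\|_2^2=x^2A'(y)/(2\gamma)$. Hence
\begin{equation}\label{eq:g}
g_x(\xi)^2\le C\xi x^2A'(y),\qquad g_x\ge c\,x\,m_j\ \text{ on }\Big[\frac{j+2}x,\frac{j+3}x\Big].
\end{equation}
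Integrating over $[0,(\lambda+3)/x]$ gives (4).

By \eqref{eq:g}, the left side of (5) is at most $C\int_0^{2y/x}g_x^2$. Put $x'=x/y$. By \eqref{eq:g} and (1),
\[\int_0^{2/x'}g_{x'}^2\lesssim A'(y-\log y)\lesssim\Delta(y).\]
Moreover,
\[\Big|\frac1{(1+i\zeta/x)^2}-\frac1{(1+i\zeta/x')^2}\Big|^2\lesssim\min\Big(\frac{\zeta^2}{x'^2},1,\frac{x^2}{\zeta^2}\Big)\lesssim\frac1{1+\zeta^2/x^2}-\frac1{1+\zeta^2/x'^2}.\]
So $\|g_x-g_{x'}\|_2^2\lesssim\Delta(y)$, and (5) follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pos}]
By Lemma~\ref{lem:rates} and Proposition~\ref{prop:W}(3), locally uniformly in $t$ and $x>0$,
\[\partial_tF\ge-CF+c\iint_{\max_j|x_j/x-1|\le\delta_0}F_1F_2F_3\,dx_1dx_2 .\]
In particular, lower bounds persist in time. Choose a set $U$ of positive measure on which $F_0\ge c$, contained in an interval of relative length $\delta_0/10$. The function
\[x\mapsto\iint\mathbf 1_U(x_1)\mathbf 1_U(x_2)\mathbf 1_U(x+x_1-x_2)\,dx_1dx_2\]
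is continuous. Its integral over $U$ is $\|\mathbf 1_U*\mathbf 1_U\|_2^2>0$. So at every positive time $F$ is bounded below on a fixed interval $[x_*,x_*+l]$, where we may take $l\le\delta_0x_*/2$.

Suppose that $F(t')$ is bounded below on $[x_*,x']$ with $x'\ge x_*+l$. Using $x_1,x_2,x_3\in[x'-l,x']$ in the gain term, we see that $F(t)$ is bounded below on $[x_*,x'+l/4]$ for every $t>t'$. Finitely many such steps, each taking an arbitrarily short time, cover any given interval.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reg}]
Fix $s_c<\sigma<s$, and put $G(x)=(1+x^4)^{-\sigma/2}$ and $\tau=\int_0^tA_\infty$. By \eqref{eq:a0}, $t\le\tau/a_0$. So Proposition~\ref{prop:apriori}(2) and Lemma~\ref{lem:rates} give $F\le MG$ with $M=Ce^{C\tau}$. Write the equation as
\[x^{n-1}\partial_tF=\int J(x,\eta)\big(F(x+\eta)-F(x)\big)\,d\eta+UF,\qquad U=x^{n-1}V.\]
Here $J(x,\eta)=J(x+\eta,-\eta)\ge0$ is the kernel of $\Dc^H+\Dc^L$, and it vanishes unless $x$ and $x+\eta$ are positive. Let a superscript $h$ denote translation by $h\in(0,1]$ in $x$. On $x>0$, the difference $F^h-F$ solves the same linear equation with the source
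\[\mathcal S=\int(J^h-J)\big(F^h(x+\eta)-F^h(x)\big)d\eta+(U^h-U)F^h-\big((x+h)^{n-1}-x^{n-1}\big)\partial_tF^h .\]
The last term has $L^1(dx)$ norm at most $CM^3h$, by Lemma~\ref{lem:rates}.

Each term of $J$ and $U$ is an integral of $W$ against two factors of $F$. Translating $x$ while the arguments of these two factors stay fixed translates $W$ by $h\mathbf e$, for a fixed vector $\mathbf e$. So the other terms of $\mathcal S$ are bounded in $L^1(dx)$ by finitely many expressions
\[CM^3\int_{\R^3}|W(\mathbf x+h\mathbf e)-W(\mathbf x)|\,\Gamma(\mathbf x)\,d\mathbf x .\]
Here $\Gamma$ is the product of $G$ at three of the four frequencies. We have $\Gamma(\mathbf x+h\mathbf e)\sim\Gamma(\mathbf x)$, and $\Gamma\lesssim GG_1G_2$ on the support of $W$. By Lemma~\ref{lem:rates}, the region $|\mathbf x|>N$ contributes at most $C/N$ to the integral. By Proposition~\ref{prop:W}(4) and homogeneity, the region $|\mathbf x|\le N$ contributes at most $CN^Ch^\ep$. Taking $N$ to be a small negative power of $h$ gives $\|\mathcal S\|_{L^1(dx)}\le CM^3h^c$.

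Now multiply the equation for $F^h-F$ by its sign and integrate. The jump term is nonpositive by symmetry, and $|V|\le CA_\infty$. With hypothesis (a), we obtain
\begin{equation}\label{eq:mod}
\int_0^\infty|F^h-F|\,x^{n-1}dx\le Ce^{C\tau}h^c .
\end{equation}

Let $\rho_N$ be a standard smooth cutoff that equals $1$ on $[1/N,N]$ and is supported in $[1/(2N),2N]$. Put
\[\Phi_1(1/x)=x^{n+6}\rho_N(x)\,\frac1h\int_0^hF(x+h')\,dh'.\]
Then $\|\partial_\xi\Phi_1\|_2\le CN^CM/h$. By \eqref{eq:mod} and $F\le MG$,
\[\|\Phi-\Phi_1\|_2^2\le Ce^{C\tau}\big(N^{-c}+N^Ch^c\big).\]
Finally,
\[A_\infty-A(y)\le2\gamma\big(e^{-2y}\|\partial_\xi\Phi_1\|_2^2+\|\Phi-\Phi_1\|_2^2\big).\]
Take $h=e^{-y/2}$ and $N=e^{c'y}$ with $c'>0$ small.
\end{proof}

\end{document}
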